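\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\lay}{\circledast}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{A layered zig-zag product, and strongly explicit\\
near-Ramanujan graphs of every degree and size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We introduce a variant of the zig-zag product of Reingold, Vadhan and
Wigderson, which we call the \emph{layered product}. It combines an
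expander with a $d$-regular graph of large girth. The result has degree
$d$ rather than $d^2$, and its second eigenvalue is still at most roughly
the sum of the two given ones.

Using it, we construct $d$-regular graphs on exactly $N$ vertices, for
every fixed $d\ge3$ and every admissible $N$, whose nontrivial adjacency
eigenvalues have absolute value at most $2\sqrt{d-1}+o(1)$. The neighbors
of a vertex are computed deterministically in time polynomial in $\log N$.
The eigenvalue bound is optimal up to the $o(1)$ term. At this level of
explicitness it was previously known only when $d-1$ is a prime power, and
only through number theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Explicit expanders}

An \emph{$(N,d,\lambda)$-graph} is a $d$-regular undirected graph on $N$
vertices whose normalized adjacency matrix has norm at most $\lambda$ on
the vectors orthogonal to the constants. For fixed $d$ and growing $N$, the
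Alon--Boppana bound \cite{Nil91} gives $\lambda\ge\rho_d-o(1)$, where
\[
\rho_d=\frac{2\sqrt{d-1}}{d}.
\]
Graphs with $\lambda\le\rho_d$ are called \emph{Ramanujan}. Friedman
\cite{Fri08} proved that random regular graphs achieve $\rho_d+o(1)$. Many
applications need graphs too large to write down. For these the family must
be \emph{strongly explicit}: a deterministic algorithm must find the
neighbors of a vertex in time $\mathrm{poly}(\log N)$.

Reingold, Vadhan and Wigderson \cite{RVW02} built strongly explicit
expanders from their zig-zag product. They obtained $\lambda=O(d^{-1/4})$,
and $O(d^{-1/3})$ with a modified product, and asked whether a similar
product can reach $O(d^{-1/2})$. Ben-Aroya and Ta-Shma \cite{BT11} reached
$d^{-1/2+o_d(1)}$, where $o_d(1)$ tends to zero as the degree grows; see
also \cite{JMRW22}. Cohen, Cohen and Maor \cite{CCM24} showed that the
quadratic loss of the original product is inherent in it.

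Number theory gives strongly explicit Ramanujan graphs when $d-1$ is a
prime power \cite{LPS88,Mar88,Mor94}; a recent construction and a survey
are in \cite{KPV26}. By combining and modifying such graphs, Alon
\cite{Alo21} obtained strongly explicit families with
$\lambda\le(2+o_d(1))/\sqrt d$ in every degree. He also obtained families
of every large size with $\lambda\le(1+\sqrt2)\sqrt{d-1}/d+o(1)$ when $d-2$
is a prime congruent to $1$ modulo $4$. Neither bound approaches $\rho_d$
for a fixed degree such as $7$.

More is known if time $\mathrm{poly}(N)$ is allowed. Following Bilu and
Linial \cite{BL06}, Mohanty, O'Donnell and Paredes \cite{MOP20} achieved
$\rho_d+\varepsilon$ in every degree, and a recent preprint \cite{OAI26}
achieves $\rho_d$ itself. The construction of \cite{MOP20} has a version
running in time $\mathrm{poly}(\log N)$, but that version needs a random
seed and succeeds only with high probability.

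We obtain the asymptotically optimal eigenvalue strongly explicitly, with
no restriction on the degree or the size.

\begin{theorem}\label{thm:main}
Fix $d\ge3$. There is a strongly explicit family containing, for every
$N>d$ with $dN$ even, a simple $(N,d,\rho_d+o(1))$-graph. The $o(1)$ term
tends to zero as $N\to\infty$.
\end{theorem}

\subsection{Overview of the construction}

The zig-zag product of graphs with eigenvalues $\lambda_1$ and $\lambda_2$
has eigenvalue at most $\lambda_1+\lambda_2$, but it squares the degree of
the second graph. The layered product $G\lay H$ keeps that degree:
\[
(N_1,D_1,\lambda_1)\lay(n,d,\lambda_2)\ \to\
\bigl(N_1D_1n\,2^{\Theta(K)},\ d,\
\lambda_1+\max\{\lambda_2,\rho_d\}+\varepsilon\bigr).
\]
The parameter $K$ can be as small as a power of $\log(N_1D_1n)$, and as
large as an exponential in the girth of $H$. The degree $D_1$ can also be
exponential in that girth. Moreover, the product doubles the girth.
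Theorem~\ref{thm:product} is the precise statement.

To build a graph on $N$ vertices, we start from a base graph with fewer
than $\log N$ vertices and logarithmic girth, which we can afford to write
down. A constant number of products with small $K$ raise the girth to a
large multiple of $\log\log N$. One product with $K\approx\log N$ then
brings the size just above $N$, and we delete the surplus vertices.

\subsection{The layered product}

A vertex of $G\lay H$ consists of a vertex of $H$, a position in $G$, a
short label $c$, and bit strings $z_1,\dots,z_s$ of rapidly increasing
lengths, called \emph{registers}. We color the edges of $H$ with $s$
colors, so that edges of the same color are far apart. Crossing an edge $e$
of color $j$ has three substeps.
\begin{enumerate}
\item Add a linear hash of $z_j$ to the label.
\item Use the label to take a step in $G$, and add to every register a
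vector determined by $e$ and the label.
\item Add the same hash of the new $z_j$ to the label.
\end{enumerate}
Substeps 1 and 3 play the roles of the zig and the zag. They make no random
choices of their own, which is why the degree remains $d$.

\subsection{Intuition}

Take the Fourier transform in each register, so that $z_j$ is replaced by a
frequency $\xi_j$. Every edge moves $z_j$, but only edges of color $j$ can
change $\xi_j$. For the edges of colors below $j$, the frequency $\xi_j$ is
therefore a fixed seed, which selects a pseudorandom signing. Since $z_j$
is much longer than the earlier registers, almost every seed is
\emph{good}: the signed graph on these edges has essentially optimal
spectral radius.

We have no way to recognize a good seed in time $\mathrm{poly}(\log N)$,
and the analysis does not need one. If $\xi_s$ is good, only the edges of
color $s$ are unaccounted for. They are far apart, so they cost little. If
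$\xi_s$ is bad, an edge of color $s$ typically leads to a good seed, and we
charge the edge to that end. We are then left with the colors below $s$,
and we try $\xi_{s-1}$, and so on. If all seeds are bad, every edge is
charged to its other end, as at the root of a tree. The number of colors is
large, so it matters that the cost is paid only once, at the first good
seed.

\subsection{Sources of the ideas}

The three substeps come from \cite{RVW02}, and the use of several registers
from \cite{BT11}. Signings with limited independence were used in
\cite{BL06,MOP20}, and characters of large abelian lifts in
\cite{ACKM19,JMOPT22}. Lemma~\ref{lem:count} is a version of the walk
counts in \cite{MOP20,JMOPT22}. The small-bias sets are those of
\cite{AGHP92}. Lemma~\ref{lem:ihara} is a standard consequence of the
Ihara--Bass formula \cite{Bas92}, and Lemma~\ref{lem:ims} is the IMS
localization formula \cite{CFKS87}. The method of deleting surplus vertices
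is Alon's \cite{Alo21}. The new ingredient is the hierarchy of seeds held
in the frequencies, together with the argument that passes from a bad seed
to the next one.

\subsection{What is not proved}

We do not remove the $o(1)$ term, and we give no rate for it. Strongly
explicit graphs of every degree with $\lambda\le\rho_d$ exactly remain an
open problem \cite{Alo21}. Also, while our product achieves the eigenvalue
asked for in \cite{RVW02}, it differs from the product there in two ways.
The graph $H$ must grow with the output, since it needs girth of order
$\log\log N$. And most of the size comes from the registers rather than
from $G$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects definitions and standard tools.
Section~\ref{sec:construction} defines the product, states its properties
and deduces Theorem~\ref{thm:main}. The product is analyzed in
Section~\ref{sec:analysis}, and the base graph is built in
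Section~\ref{sec:base}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\ge3$ is fixed, $q=d-1$, and $\varepsilon\in(0,1]$ is
rational. Logarithms are to base $2$.

\subsection{Graphs, rotations and lifts}

As in \cite{RVW02}, a regular graph $G$ is given by its \emph{rotation
map}: $\Rot_G(u,i)=(u',i')$ means that edge number $i$ at $u$ is edge
number $i'$ at $u'$. We write $\lambda(G)$ for the least $\lambda$ such
that $G$ is an $(N,D,\lambda)$-graph; it is $0$ for a one-vertex graph. The
first factor of a product may have loops and parallel edges. All other
graphs are simple.

A walk is \emph{nonbacktracking} if it never reverses the step it has just
taken. A $d$-regular graph of girth at least $g$ has at least $2^{g/2}$
vertices. We also use the Moore bound of Alon, Hoory and Linial
\cite{AHL02}, in the following form: a graph of average degree $D\ge2$ and
girth at least $g$ has at least $(D-1)^{g/2-1}$ vertices.

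A \emph{lift} of $H$ with fiber $\Omega$ is given by permutations
$\tau_{uu'}=\tau_{u'u}^{-1}$ of $\Omega$, one for each directed edge. It
joins $(u,\omega)$ to $(u',\tau_{uu'}\omega)$. Nonbacktracking walks in the
lift project to nonbacktracking walks in $H$. So if $H$ has girth at least
$g$, the lift does too. For the same reason, distinct vertices over one
vertex are at distance at least $g$, and distinct edges over one edge are
at distance at least $g-1$. (The distance between edges is the least
distance between their endpoints.)

\begin{definition}\label{def:color}
Let $R=\lceil3/\sqrt\varepsilon\,\rceil$ and $s=2d^{2R}$. An
\emph{$\varepsilon$-coloring} of a $d$-regular graph assigns colors in
$[s]$ to its edges so that distinct edges of the same color are at distance
at least $2R$.
\end{definition}

The greedy algorithm finds such a coloring, since fewer than $s$ other
edges lie at distance less than $2R$ from a given edge. If $H$ has girth
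greater than $2R$, an $\varepsilon$-coloring of $H$ pulls back to an
$\varepsilon$-coloring of any lift.

\subsection{Connections and eigenvalues}

A \emph{connection} on a graph $J$ consists of a finite-dimensional complex
inner product space $\cW$ and unitaries $\Pi_{uu'}=\Pi_{u'u}^*$ on $\cW$,
one for each directed edge. Its adjacency operator $A$ acts on
$\cW$-valued functions on vertices. Its nonbacktracking operator $B$ acts
on $\cW$-valued functions on directed edges. They are defined by
\[
(Ax)_u=\sum_{u'\sim u}\Pi_{uu'}x_{u'},\qquad
(By)_{uu'}=\Pi_{uu'}\sum_{u''\sim u',\ u''\ne u}y_{u'u''}.
\]
We write $r(B)$ for the spectral radius of $B$, and $x_S$ for the
restriction of $x$ to a set $S$ of vertices.

A lift of a $d$-regular graph $H$ defines the connection
$\Pi_{uu'}\psi=\psi\circ\tau_{uu'}$ on the functions $\psi$ on $\Omega$
with sum zero. The second eigenvalue of the lift is then
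$\max\{\lambda(H),\|A\|/d\}$.

For a parameter $0<t<1$ and an edge $e=uu'$, put
\[
\kappa=\frac1t-t,\qquad
\varphi_e(x)=2\re\langle x_u,\Pi_{uu'}x_{u'}\rangle
-t\|x_u\|^2-t\|x_{u'}\|^2,\qquad
\Phi_J=\sum_{e\in E(J)}\varphi_e .
\]
Note that $\varphi_e(x)\le0$ if $x$ vanishes at an endpoint of $e$. Since
$2ab\le a^2/t+tb^2$, an edge can also be charged to either endpoint:
\begin{equation}\label{eq:charge}
\varphi_e(x)\le\kappa\|x_u\|^2\qquad\text{for each }u\in e.
\end{equation}

\begin{lemma}\label{lem:ihara}
If $r(B)<1/t$, then $\Phi_J(x)\le\kappa\|x\|^2$ for all $x$. If moreover
$J$ is $d$-regular, then $\|A\|\le1/t+qt$.
\end{lemma}

\begin{proof}
Let $\Delta(\theta)=I-\theta A+\theta^2(\mathrm{Deg}-I)$, where
$\mathrm{Deg}$ multiplies by the degree. Then
$\langle x,\Delta(t)x\rangle=t(\kappa\|x\|^2-\Phi_J(x))$. As
$\Delta(0)=I$, it suffices to show that $\Delta(\theta)$ is invertible for
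$0<\theta\le t$. Suppose $\Delta(\theta)x=0$ with $x\neq0$, and let
$y_{uu'}=\Pi_{uu'}x_{u'}-\theta x_u$. Then
$\sum_{u'\sim u}y_{uu'}=(1/\theta-\theta)x_u$, so $y\ne0$, and
\[
(By)_{uu'}=\Pi_{uu'}\bigl((1/\theta-\theta)x_{u'}-y_{u'u}\bigr)
=y_{uu'}/\theta .
\]
This contradicts $r(B)<1/t$. In the regular case we get
$A\preceq(\kappa+dt)I=(1/t+qt)I$, and the connection $-\Pi$ gives the same
bound for $-A$.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{lem:ims}
Let $J$ have maximum degree at most $d$ and carry a connection. Let $S$ be
a set of vertices and $L$ a positive integer. Given $x$, define
\[
x'_u=x_u\cos\theta_u,\qquad x''_u=x_u\sin\theta_u,\qquad
\theta_u=\frac\pi2\min\Bigl\{1,\frac{\mathrm{dist}_J(u,S)}L\Bigr\}.
\]
Then $x'$ is supported at distance less than $L$ from $S$, $x''$ vanishes
on $S$, $\|x'_u\|^2+\|x''_u\|^2=\|x_u\|^2$ for all $u$, and
\[
\bigl|\langle x,Ax\rangle-\langle x',Ax'\rangle-\langle x'',Ax''\rangle
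\bigr|\le\frac{2d}{L^2}\|x\|^2 .
\]
\end{lemma}

\begin{proof}
An edge $uu'$ contributes
$2\re\langle x_u,\Pi_{uu'}x_{u'}\rangle(1-\cos(\theta_u-\theta_{u'}))$ to
the difference. In absolute value this is at most
$(\|x_u\|^2+\|x_{u'}\|^2)\pi^2/(8L^2)$.
\end{proof}

\section{The layered product and the expander construction}
\label{sec:construction}

We first define the product and state its properties. We then derive
Theorem~\ref{thm:main}, leaving the eigenvalue analysis of the product to
Section~\ref{sec:analysis}.

\subsection{The layered product}

Let $G$ be an $(N_1,D_1,\lambda_1)$-graph. Let $H$ be an
$(n,d,\lambda_2)$-graph on $[n]$ of girth at least $g$, with an
$\varepsilon$-coloring. Put $h=\lceil\log(n^2N_1D_1)\rceil$. We assume that
the integers $K$ and $D_1$ satisfy
\begin{equation}\label{eq:adm}
h^C\le K\le2^{g/C},\qquad D_1\le2^{g/C},
\end{equation}
where $C=C(d,\varepsilon)\ge\max\{200,4s+1\}$ is a large integer chosen in
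Section~\ref{sec:analysis}. Let $f=\lfloor g/24\rfloor$. From
\eqref{eq:adm} and $n\ge2^{g/2}$ we have
\begin{equation}\label{eq:sizes}
C^2\le g\le h,\qquad K\le2^{f/2},\qquad D_1^2\le2^{f/2},\qquad
2^{12f}\le n .
\end{equation}
Elements of binary fields are identified with bit strings through fixed
bases. For a bit string $z$, let $P_z$ be the polynomial over $\F_2$ with
coefficient sequence $z$. The product has the following ingredients.

\medskip\noindent\emph{Registers.}
Split $z\in\F_2^K$ into consecutive blocks $z_1,\dots,z_s$. Block $j<s$ has
length $K_j=h^{4j}$, and block $s$ has the remaining length
$K_s\ge h^{4s}$. Put $k_j=h^{4j-2}$.

\medskip\noindent\emph{Labels.}
A label is a triple $c=(c_0,c_1,c_2)\in\F_{2^f}^3=\F_2^{3f}$. Let
\[
b(c)=\bigl(\mathrm{Tr}(c_1c_2^{\,i})\bigr)_{0\le i<K}\in\F_2^K,
\]
where $\mathrm{Tr}$ is the trace to $\F_2$ and $0^0=1$. Its $j$th block is
$b_j(c)$.

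\medskip\noindent\emph{Edge vectors.}
Since $n^2\le2^h$, we may regard the edges of $H$ as distinct elements of
$\F_{2^h}$. The vector $a(e)\in\F_2^K$ has $j$th block
\[
a_j(e)=(\underbrace{0,\dots,0}_{2k_jf\text{ bits}},\ 1,e,e^2,\dots,
e^{2k_j-1},\ 0,\dots,0),
\]
where each power takes $h$ bits. This fits because $2k_j(f+h)\le K_j$.

\medskip\noindent\emph{Hashes.}
Let $Y=\F_{2^{6f}}^2$. For $y\in Y$ and a block $z_j$, let $\ell_y(z_j)$ be
the first $3f$ bits of $y_1P_{z_j}(y_2)$. This is linear in $z_j$. Number
the elements of $Y$, and let $y(e)$ be the smaller endpoint of $e$ modulo
$|Y|$. Since $|Y|\le n$, each $y$ is assigned to at most $2dn/|Y|$ edges.

\medskip\noindent\emph{Steps in $G$.}
Let $V=[N_1]\times\Z_{D_1}$. Given a label $c$, read $c_0$ as an integer
and reduce it modulo $D_1^2$ to get a pair $(i,i')\in\Z_{D_1}^2$. The
permutation $\sigma_c$ of $V$ adds $i$ to the second coordinate, applies
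$\Rot_G$, and adds $i'$ to the second coordinate.

\begin{lemma}\label{lem:tools}
For uniformly random $c$ and $y$, the following hold.
\begin{enumerate}
\item[(a)] If $\zeta\in\F_2^K$ is nonzero, then
$|\E_c(-1)^{\zeta\cdot b(c)}|\le2^{-f/2}$.
\item[(b)] If $w\in\F_2^{3f}$ and $z_j\in\F_2^{K_j}$ are nonzero, then
$|\E_y(-1)^{w\cdot\ell_y(z_j)}|\le2^{-5f}$.
\item[(c)] The average of the permutation matrices of the $\sigma_c$ has
norm at most $\lambda_1+2^{-f/2}$ on functions with sum zero.
\end{enumerate}
Moreover, for any edges $e_i$ and labels $c^{(i)}$:
\begin{enumerate}
\item[(d)] If $p\le2k_j$ and
$\sum_{i=1}^p\bigl(a_j(e_i)+b_j(c^{(i)})\bigr)=0$, then every edge occurs
an even number of times among $e_1,\dots,e_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The expectations in (a) and (b) equal $\Pr[P_\zeta(c_2)=0]\le K2^{-f}$ and
$\Pr[P_{z_j}(y_2)=0]\le K2^{-6f}$, respectively.

For (c), suppose first that $(i,i')$ is exactly uniform. The average is
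then the normalized adjacency matrix of $G$ tensored with the projection
onto constants, so its norm on functions with sum zero is at most
$\lambda_1$. The true probability of each pair differs from $D_1^{-2}$ by
at most $2^{-f}$. This adds at most $D_1^22^{-f}$.

For (d), the sequence $b_j(c)$ satisfies the linear recurrence given by the
minimal polynomial of $c_2$, which has degree at most $f$. Hence
$\sum_ib_j(c^{(i)})$ satisfies a recurrence of order at most $2k_jf$. This
sum equals $\sum_ia_j(e_i)$, so its first $2k_jf$ bits vanish, and
therefore all its bits do. Thus $\sum_ia_j(e_i)=0$. By the Vandermonde
determinant, the vectors $a_j(e)$ of up to $2k_j$ distinct edges are
linearly independent.
\end{proof}

\begin{definition}
The \emph{layered product} $G\lay H$ is the $d$-regular graph on
$[n]\times V\times\F_2^{3f}\times\F_2^K$ whose rotation map, on input
$((u,v,c,z),i)$, is computed as follows.
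\begin{enumerate}
\item Let $(u',i')=\Rot_H(u,i)$ and $e=uu'$. Let $j$ be the color of $e$,
and $y=y(e)$.
\item Let $c'=c+\ell_y(z_j)$.
\item Let $z'=z+a(e)+b(c')$. Let $v'=\sigma_{c'}(v)$ if $u<u'$, and
$v'=\sigma_{c'}^{-1}(v)$ otherwise.
\item Let $c''=c'+\ell_y(z'_j)$.
\item Output $((u',v',c'',z'),i')$.
\end{enumerate}
\end{definition}

Applying the map to its own output recovers $c'$, then $z$ and $v$, and
then $c$. So the map is an involution, and $G\lay H$ is a lift of $H$.

\begin{theorem}\label{thm:product}
There is a computable constant $C=C(d,\varepsilon)$ such that, whenever
\eqref{eq:adm} holds, $G\lay H$ is a
\[
\bigl(nN_1D_12^{3f+K},\ d,\
\lambda_1+\max\{\lambda_2,\rho_d\}+\varepsilon\bigr)\text{-graph}
\]
of girth at least $2g$. Its rotation map can be computed in time
$\mathrm{poly}(K)$, with an absolute exponent, using one query each to
$\Rot_G$, $\Rot_H$ and the coloring.
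\end{theorem}

The running time follows from the definition, because $\F_{2^m}$ can be
constructed deterministically in time $\mathrm{poly}(m)$ \cite{Sho90}. For
the girth, consider a cycle of length less than $2g\le2k_1$. It returns
$z_1$ to its initial value, so by Lemma~\ref{lem:tools}(d) its projection
uses every edge of $H$ an even number of times. The projection is a closed
nonbacktracking walk, so it uses at least $g$ distinct edges. Its length is
then at least $2g$, a contradiction.

\subsection{The recursion}

The recursion starts from the following graphs, which are constructed in
Section~\ref{sec:base}.

\begin{proposition}\label{prop:base}
There are a computable constant $C_1=C_1(d,\varepsilon)\ge1$ and an
algorithm that, given $g\ge1$, writes down an
$(n,d,\rho_d+\varepsilon)$-graph of girth at least $g$ in time at most
$2^{C_1g}$. In particular, $n\le2^{C_1g}$.
\end{proposition}

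Fix $\varepsilon$ and let $C=C(d,\varepsilon)$. Let $T$ be the least
integer with $2^T\ge4CC_1$, and let $C'=C(d,\varepsilon/T)$. Given a large
$N$, put
\[
m=\lceil\log N\rceil,\qquad g_0=\lfloor\log(m/2)/C_1\rfloor,\qquad
g_i=2^ig_0 .
\]
Let $H_0$ be the graph of Proposition~\ref{prop:base} for girth $g_0$.
Writing $n_i$ for the size of $H_i$, we have $n_0\le m/2$. Let $\bullet$
be a single vertex with one loop, and define
\[
H_{i+1}=\bullet\lay H_i\qquad(0\le i<T),
\]
with error $\varepsilon/T$, girth parameter $g_i$, and
$K=\lceil2\log n_i\rceil^{C'}$.

The last product has error $\varepsilon$ and girth parameter $g_T$, which
determines $f$. Let $K$ be the largest integer with
$n_Tm^22^{3f+K}\le N$. Let $M$ be the least positive integer with
\[
N':=n_TM^22^{3f+K}\ge N .
\]
Then $m\le M\le2m$. Let $G_M$ be the complete graph with loops, which is an
$(M,M,0)$-graph, and put $X=G_M\lay H_T$. All colorings are pulled back
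from greedy colorings of $H_0$.

\begin{theorem}\label{thm:recursion}
For $N\ge N_0(d,\varepsilon)$, the graph $X$ is an
$(N',d,\rho_d+3\varepsilon)$-graph and a lift of $H_0$, and
$0\le N'-N\le2N'/m$. Its rotation map can be computed in time
$\mathrm{poly}(\log N)$, for a polynomial independent of $\varepsilon$.
\end{theorem}

\begin{proof}
Here implied constants may depend on $d$ and $\varepsilon$. Since $T$ is
constant, induction gives $\log n_i\le(\log m)^{O(1)}$ for $i\le T$. On the
other hand $2^{g_i/C'}\ge m^{\Omega(1)}$. So \eqref{eq:adm} holds in the
first $T$ products when $N$ is large. By Theorem~\ref{thm:product}, $H_i$
has girth at least $g_i$, and $\lambda(H_T)\le\rho_d+2\varepsilon$.

In the last product, $h\le(\log m)^{O(1)}$ and
$m-(\log m)^{O(1)}\le K\le m$. Also
$g_T\ge2^T(\log m)/(2C_1)\ge C\log(2m)$. So \eqref{eq:adm} holds again, and
$\lambda(X)\le\rho_d+3\varepsilon$. The minimality of $M$ gives
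$N'-N\le N'(2M-1)/M^2\le2N'/m$.

The graph $H_0$ and its colorings are computed in time $\mathrm{poly}(m)$.
Each of the $T+1$ products has $K\le m$ and makes one query to the previous
rotation map. Once $T<m$, the total time is a fixed polynomial in $m$.
\end{proof}

\subsection{Every size}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\varepsilon$, and let $N$ be large with $dN$ even. Number the vertices
of $X$ lexicographically and delete the first $N'-N$. Since
$N'-N\le N'/n_0$, they all lie over one vertex of $H_0$, so they are at
distance at least $g_0$ from each other. Let $S$ be the set of their
$d(N'-N)$ neighbors. This number is even. In the remaining graph, distinct
vertices of $S$ are at distance at least $g_0-2$.

List the pairs $(w,i)$ with $w$ deleted and $i\in[d]$ in order, and match
them consecutively. This defines a perfect matching on $S$. Adding it gives
a simple $d$-regular graph $X'$ on $N$ vertices, whose rotation map needs
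at most two queries to $\Rot_X$.

Let $x$ be a unit vector on $X'$ with sum zero. Apply Lemma~\ref{lem:ims}
to $X'$ and $S$, with the trivial connection and $L=R$. The set $U$ of
vertices at distance less than $R$ from $S$ induces a forest in $X'$ once
$g_0\ge2R+2$. A forest of maximum degree at most $d$ has adjacency norm at
most $2\sqrt q$, so
\[
|\langle x',A_{X'}x'\rangle|\le d\rho_d\|x'\|^2 .
\]
The vector $x''$ vanishes on $S$, so after extension by zero it has the
same quadratic form in $X$ as in $X'$. It agrees with $x$ outside $U$, so
$|\sum_ux''_u|=|\sum_{u\in U}(x_u-x''_u)|\le\sqrt{|U|}$. Therefore
\[
|\langle x'',A_{X'}x''\rangle|\le d\lambda(X)\|x''\|^2+d|U|/N' .
\]
We have $|U|/N'\le2d^{R+1}/m$ and $2/R^2\le\varepsilon/4$. Hence
$\lambda(X')\le\rho_d+4\varepsilon$ for all $N$ above a threshold
computable from $d$ and $\varepsilon$.

It remains to let $\varepsilon$ tend to zero. On input $N$, spend $\log N$
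steps computing the constants and thresholds for
$\varepsilon=1,\frac12,\frac13,\dots$. Use the smallest $\varepsilon$ whose
threshold has been computed and is at most $N$. If there is none, use a
$d$-regular circulant graph. The chosen $\varepsilon$ tends to zero with
$N$, and the running time is a fixed polynomial in $\log N$.
\end{proof}

\section{Analysis of the layered product}\label{sec:analysis}

We now prove the eigenvalue bound of Theorem~\ref{thm:product}. The first
two subsections concern arbitrary connections. The third describes the
product in the Fourier basis, and the fourth is an induction on the colors.

\subsection{Two bounds on the nonbacktracking operator}

The first bound will handle the good seeds. A \emph{$k$-pair} is a pair
$(W,W')$ of nonbacktracking walks of length $k$ with the same first vertex
and the same last vertex. It is \emph{doubled} if no edge is used exactly
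once by the two walks together. Let $\Pi_W$ be the product of the unitaries
along $W$. Expanding the Frobenius norm gives
\begin{equation}\label{eq:frob}
r(B)^{2k}\le\|B^k\|_F^2=\sum_{(W,W')}\nu(W,W')\tr(\Pi_W\Pi_{W'}^*).
\end{equation}
The sum is over $k$-pairs. The coefficient $\nu(W,W')\le d$ is zero unless
the walks have the same first edge, in which case it counts their common
nonbacktracking extensions by one step.

\begin{lemma}\label{lem:count}
For every $\gamma>0$ there is $C_0=C_0(d,\gamma)$ with the following
property. Let $J$ have $n$ vertices, maximum degree at most $d$, and girth
at least $g$. Suppose $k\ge C_0$ and $g\ge C_0\log k$. Consider a random
connection on a fixed space $\cW$ such that $\E\tr(\Pi_W\Pi_{W'}^*)=0$ for
every $k$-pair that is not doubled. Then
\[
\E\|B^k\|_F^2\le n\dim\cW\cdot((1+\gamma)q)^k,
\]
and hence
$\Pr[r(B)\ge(1+\gamma)\sqrt q\,]\le n\dim\cW\cdot(1+\gamma)^{-k}$.
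\end{lemma}

\begin{proof}
We count the doubled pairs. In this proof, $o(k)$ denotes a quantity whose
ratio to $k$ tends to zero uniformly as $C_0\to\infty$.

The union $J'$ of a doubled pair is connected and has at most $k$ edges, so
it has at most $k+1$ vertices. At most two of them have degree $1$. By the
Moore bound, its average degree is at most $2+\theta$, where
$\theta=(k+1)^{2/(g-2)}-1$. So at most $\theta(k+1)+4=o(k)$ of its vertices
have degree other than $2$.

Describe $J'$ by a breadth-first search from the first vertex of the walks.
There are $n$ choices for this root and at most $2^d$ for its edges. There
are $2^{o(k)}$ choices for the number of further vertices and for the
positions, in the search order, of those whose degree is not $2$. Each of
those has at most $2^d$ possible sets of edges. Each remaining vertex has
at most $q$, because the edge by which it was found is known. So there are
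at most $nq^k2^{o(k)}$ choices for the rooted graph $J'$.

Let $p=\lfloor(g-1)/2\rfloor$. A nonbacktracking walk of length at most $p$
is determined by its ends. Given $J'$ and the root, each of $W,W'$ is
therefore determined by its vertices at times $p,2p,\dots$ and $k$. This
leaves at most $(k+1)^{2\lceil k/p\rceil}=2^{o(k)}$ choices.

Each doubled pair contributes at most $d\dim\cW$ in absolute value to
\eqref{eq:frob}. This proves the first bound when $C_0$ is large. The
second is Markov's inequality.
\end{proof}

The second bound holds for every connection, but only on small sets.

\begin{lemma}\label{lem:small}
For every $\gamma>0$ there is $\alpha=\alpha(d,\gamma)>0$ with the
following property. Let $H$ be a $d$-regular graph on $n$ vertices with
$d\lambda(H)\le\mu+q/\mu$, where $\mu\ge\sqrt q$, and let
$|U|\le\alpha n$. Then every connection on a subgraph of $H[U]$ has
$r(B)<(1+\gamma)\mu$.
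\end{lemma}

\begin{proof}
Choose $p$ with $2p+3<(1+\gamma)^p$, and put $\alpha=d^{-p}$. Let $A_i$ be
the matrix counting nonbacktracking walks of length $i$ in $H$. The
recurrences $A_2=A_1^2-dI$ and $A_{i+1}=A_1A_i-qA_{i-1}$ for $i\ge2$ give
\[
\sum_{i\ge0}A_i\theta^i=(1-\theta^2)(I-\theta A_1+q\theta^2I)^{-1}.
\]
A nontrivial eigenvalue of $A_1$ can be written as $\mu_1+\mu_2$ with
$\mu_1\mu_2=q$ and $|\mu_1|,|\mu_2|\le\mu$. The corresponding eigenvalue of
$A_p$ is then at most $2(p+1)\mu^p$ in absolute value. The trivial
eigenvalue of $A_p$ is at most $d^p$. So the $U\times U$ submatrix of $A_p$
has norm at most $\alpha d^p+2(p+1)\mu^p\le(2p+3)\mu^p$.

It follows that $H[U]$ contains at most $n((2p+3)\mu^p)^i$ nonbacktracking
walks of length $ip$. The norm of $B^{ip}$ is at most $d$ times this
number. Letting $i\to\infty$ gives $r(B)^p\le(2p+3)\mu^p$.
\end{proof}

\subsection{Charging the edges}

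We refine \eqref{eq:charge} as follows. If an edge moves a subspace almost
entirely off itself, then the edge can be charged to the complement of that
subspace at its two ends.

\begin{lemma}\label{lem:edge}
Let $e=uu'$, and let $Q$ be an orthogonal projection on $\cW$ with
$\|Q\Pi_{uu'}Q\|\le\delta$. Then, with $Q^\perp=I-Q$,
\[
\varphi_e(x)\le\delta\bigl(\|x_u\|^2+\|x_{u'}\|^2\bigr)
+\kappa\bigl(\|Q^\perp x_u\|^2+\|Q^\perp x_{u'}\|^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $Q'=\Pi_{uu'}Q\Pi_{uu'}^*$ and $y=\Pi_{uu'}x_{u'}$, so that
$\|QQ'\|\le\delta$. Put
\[
Z=(1/t+\delta)I-\kappa Q,\qquad Z'=(1/t+\delta)I-\kappa Q' .
\]
The assertion is that
$2\re\langle x_u,y\rangle\le\langle x_u,Zx_u\rangle+\langle y,Z'y\rangle$.
As $Z$ is positive definite, it suffices to show $Z^{-1}\preceq Z'$.

We have $Z^{-1}=\beta I+\eta Q$, where $\beta=1/(1/t+\delta)$ and
$\eta=1/(t+\delta)-\beta\ge0$. So we need
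$\|\eta Q+\kappa Q'\|\le\theta$, where $\theta=1/t+\delta-\beta$. Write
$\eta Q+\kappa Q'=MM^*$ with $M=(\sqrt\eta\,Q\ \ \sqrt\kappa\,Q')$.
Bounding the four blocks of $M^*M$ shows that its norm is at most that of
\[
\begin{pmatrix}\eta&\delta\sqrt{\eta\kappa}\\
\delta\sqrt{\eta\kappa}&\kappa\end{pmatrix}.
\]
Now $\theta-\kappa=t+\delta-\beta\ge\delta$ and
$\theta-\eta\ge\delta/(t(t+\delta))\ge\delta\eta\kappa$. Thus both are
nonnegative and their product is at least $\delta^2\eta\kappa$. So this
matrix has norm at most $\theta$.
\end{proof}

The next lemma says that charges placed on well-separated vertices cost
little.

\begin{lemma}\label{lem:sparse}
Let $J$ have maximum degree at most $d$ and girth greater than $2R$. Let
$S$ be a set of vertices at pairwise distance at least $2R$ in $J$. Suppose
$\Phi_J(x)\le\kappa\|x\|^2$ for all $x$ supported on a set $U$. Then for
all such $x$,
\[
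\Phi_J(x)+\kappa\|x_S\|^2\le(\kappa+2d/R^2)\|x\|^2 .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ims} with $L=R$. The vertices at distance less than
$R$ from $S$ induce a forest with one vertex of $S$ in each tree. Use
\eqref{eq:charge} to charge each edge of this forest to its endpoint
farther from $S$. Every other edge has $\varphi_e(x')\le0$. No vertex is
charged twice and no vertex of $S$ is charged, so
$\Phi_J(x')+\kappa\|x_S\|^2\le\kappa\|x'\|^2$. By hypothesis
$\Phi_J(x'')\le\kappa\|x''\|^2$. Add these two bounds and the localization
error.
\end{proof}

\subsection{Good and bad frequencies}

We return to $G\lay H$. From now on $\cW$ is the space of functions with
sum zero on the fiber $V\times\F_2^{3f}\times\F_2^K$, and $\Pi$ is the
connection of the lift. We may assume $\lambda_2\le1$. Define
$\mu\in[\sqrt q,q]$ by $\mu+q/\mu=d\max\{\lambda_2,\rho_d\}$, and set
\[
\gamma=\frac\varepsilon4,\qquad t=\frac1{(1+\gamma)\mu},\qquad
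\delta=\lambda_1+2^{-f/2},\qquad
L=\bigl\lceil3\sqrt{s/\varepsilon}\,\bigr\rceil .
\]
Take $C_0$ and $\alpha$ from Lemmas~\ref{lem:count} and~\ref{lem:small}. By
\eqref{eq:sizes}, the numbers $g,h,f$ all grow with $C$. We choose
$C\ge C_0$ large enough to ensure
\begin{equation}\label{eq:large}
g>2R,\qquad(1+\gamma)^h\ge2^5,\qquad2^{-f/2}\le\varepsilon/4,\qquad
4d^{L+1}2^{-f}\le\alpha .
\end{equation}

Fix a color $j$, and let $J$ be the spanning subgraph of $H$ formed by the
edges of colors less than $j$. A \emph{frequency} is a tuple
$\xi=(\xi_j,\dots,\xi_s)$ with $\xi_i\in\F_2^{K_i}$. Consider the functions
\begin{equation}\label{eq:sector}
\psi(v,c,z_1,\dots,z_{j-1})\,(-1)^{\xi_j\cdot z_j+\dots+\xi_s\cdot z_s}.
\end{equation}
An edge of $J$ does not read the registers $z_j,\dots,z_s$; it only adds to
them. So it preserves this space of functions, and we obtain a connection
on $J$ for each $\xi$. Call $\xi$ \emph{good} if this connection has
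$r(B)<1/t$, and \emph{bad} otherwise. Let $\cW_\xi$ consist of the
functions \eqref{eq:sector} with sum zero, which is a restriction only when
$\xi=0$. Then $\cW=\bigoplus_\xi\cW_\xi$ is an orthogonal decomposition.

\begin{claim}\label{clm:rare}
For every choice of $\xi_{j+1},\dots,\xi_s$, at most a $2^{-h}$ fraction of
the values of $\xi_j$ make $\xi$ bad.
\end{claim}

\begin{proof}[Proof of claim]
Choose $\xi_j$ uniformly and let $k=k_j$. An edge $e$ of $J$ acts on $\psi$
by a signed permutation matrix. The permutation does not depend on $\xi$.
Each sign is $(-1)^{\sum_{i\ge j}\xi_i\cdot(a_i(e)+b_i(c'))}$, where the
label $c'$ is determined by the edge and the matrix entry. So if a $k$-pair
has edges $e_1,\dots,e_{2k}$, then $\tr(\Pi_W\Pi_{W'}^*)$ is a sum of terms
\[
\pm(-1)^{\xi_j\cdot\sum_{i=1}^{2k}(a_j(e_i)+b_j(c^{(i)}))},
\]
in which the leading sign and the labels do not depend on $\xi_j$. If the
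pair is not doubled, each term has mean zero by Lemma~\ref{lem:tools}(d).

We have $k\ge h^2\ge C_0$ and $C_0\log k\le C\log K\le g$, so
Lemma~\ref{lem:count} applies. The logarithm of $n$ times the dimension is
at most
\[
h+3f+K_1+\dots+K_{j-1}\le4h^{4j-3}=4k/h .
\]
By \eqref{eq:large}, the probability that $\xi$ is bad is at most
$2^{4k/h}(1+\gamma)^{-k}\le2^{-k/h}\le2^{-h}$.
\end{proof}

An edge of color $j$ will change $\xi_j$ by a vector $\ell_y^Tw$, where
$\ell_y^T:\F_2^{3f}\to\F_2^{K_j}$ is the transpose of the hash. We show
that all moves between bad frequencies can be excluded by forbidding a few
hashes at each of them.

\begin{claim}\label{clm:peel}
There are sets $F(\xi)\subseteq Y$ of size at most $2^{-f}|Y|$, one for
each bad $\xi$, such that the following hold for all $y\in Y$ and $w\ne0$.
\begin{enumerate}
\item[(i)] If $\xi$ is bad and $\xi_j=\ell_y^Tw$, then $y\in F(\xi)$.
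\item[(ii)] If $\xi$ and $\xi'$ are bad (possibly equal), agree beyond
block $j$, and satisfy $\xi_j+\xi'_j=\ell_y^Tw$, then
$y\in F(\xi)\cup F(\xi')$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
Fix $\xi_{j+1},\dots,\xi_s$. Let $\mathcal B$ be a nonempty set of bad
values of $\xi_j$, and let $\mathcal B^+=\mathcal B\cup\{0\}$. Then
$|\mathcal B^+|\le2|\mathcal B|$, and $\mathcal B^+$ has density at most
$2^{1-h}\le2^{-5f}$.

For fixed $w\ne0$, consider the random walk on $\F_2^{K_j}$ that adds
$\ell_y^Tw$ for a uniform $y$. Its nontrivial eigenvalues are the
expectations in Lemma~\ref{lem:tools}(b). Splitting the indicator of
$\mathcal B^+$ into its constant and nonconstant parts gives
\[
\sum_{\xi_j\in\mathcal B^+}\Pr_y[\xi_j+\ell_y^Tw\in\mathcal B^+]
\le2\cdot2^{-5f}|\mathcal B^+|\le4\cdot2^{-5f}|\mathcal B| .
\]
Sum over the fewer than $2^{3f}$ choices of $w$. It follows that for some
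$\xi_j\in\mathcal B$ the set
\[
F(\xi)=\{y:\ \xi_j+\ell_y^Tw\in\mathcal B^+\text{ for some }w\ne0\}
\]
has density at most $4\cdot2^{-2f}\le2^{-f}$.

Start with all bad values. Define $F(\xi)$ in this way for one of them,
remove it from $\mathcal B$, and repeat. Property (i) holds because $0$ is
always in $\mathcal B^+$. In (ii), $y$ belongs to the set of whichever of
$\xi,\xi'$ was removed first.
\end{proof}

For an edge $e$ of color $j$, let $Q_e$ be the orthogonal projection onto
the sum of the spaces $\cW_\xi$ with $\xi$ bad and $y(e)\notin F(\xi)$.

\begin{claim}\label{clm:escape}
If $e=uu'$ has color $j$, then $\|Q_e\Pi_{uu'}Q_e\|\le\delta$.
\end{claim}

\begin{proof}[Proof of claim]
Let $y=y(e)$. The three substeps give $\Pi_{uu'}=\Lambda\Theta\Lambda$,
where
\begin{align*}
(\Lambda\psi)(v,c,z)&=\psi(v,\,c+\ell_y(z_j),\,z),\\
(\Theta\psi)(v,c,z)&=\psi(\sigma_c^{\pm1}v,\,c,\,z+a(e)+b(c)).
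\end{align*}
For $w\in\F_2^{3f}$ and $\zeta\in\F_2^K$, let $\mathcal E(w,\zeta)$ consist
of the functions in $\cW$ of the form
$\psi(v)(-1)^{w\cdot c+\zeta\cdot z}$. These spaces are orthogonal and span
$\cW$, and $\mathcal E(w,\zeta)\subseteq\cW_{(\zeta_j,\dots,\zeta_s)}$. Let
$\tilde w\in\F_2^K$ have $j$th block $\ell_y^Tw$ and all other blocks zero.

The operator $\Lambda$ maps $\mathcal E(w,\zeta)$ onto
$\mathcal E(w,\zeta+\tilde w)$, and $\Theta$ preserves $\zeta$. So
$\Pi_{uu'}$ maps $\mathcal E(w,\zeta)$ into
$\bigoplus_{w'}\mathcal E(w',\zeta+\tilde w+\tilde w')$. By
Claim~\ref{clm:peel}(ii), the space $\mathcal E(w,\zeta)$ and a summand
with $w'\ne w$ cannot both lie in the range of $Q_e$. Hence
$Q_e\Pi_{uu'}Q_e$ is block diagonal.

Consider a space $\mathcal E(w,\zeta)$ in the range of $Q_e$. Its block is
unitarily equivalent to the compression of $\Theta$ to
$\mathcal E(w,\zeta+\tilde w)$. Since $\sigma_c$ depends only on $c_0$ and
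$b(c)$ only on $(c_1,c_2)$, this compression is
\[
\psi\ \mapsto\ \pm\,\E_c\bigl[(-1)^{(\zeta+\tilde w)\cdot b(c)}\bigr]\cdot
\E_c\bigl[\psi\circ\sigma_c^{\pm1}\bigr].
\]
If $\zeta\ne\tilde w$, its norm is at most $2^{-f/2}$ by
Lemma~\ref{lem:tools}(a). If $\zeta=\tilde w$, then
Claim~\ref{clm:peel}(i) forces $w=0$, and so $\zeta=0$. In that case $\psi$
has sum zero on $V$, and the norm is at most $\delta$ by
Lemma~\ref{lem:tools}(c).
\end{proof}

\subsection{The eigenvalue bound}

For $0\le j\le s$ and a $\cW$-valued function $x$ on the vertices of $H$,
let
\[
\Psi_j(x)=\sum_{e=uu'\text{ of color}\le j}
\bigl(\varphi_e(x)-\delta\|x_u\|^2-\delta\|x_{u'}\|^2\bigr),\qquad
\kappa_j=\kappa+\frac{2d}{R^2}+\frac{2dj}{L^2}.
\]
The term $2d/R^2$ is not multiplied by $j$. This is essential, because the
number of colors depends on $R$, while $L$ was chosen afterwards.

\begin{claim}\label{clm:induct}
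$\Psi_j(x)\le\kappa_j\|x\|^2$ for all $j$ and $x$.
\end{claim}

\begin{proof}[Proof of claim]
This is clear for $j=0$. Let $j\ge1$, use the notation of the previous
subsection for this color, and write $x=\sum_\xi x^\xi$ with $x^\xi$ taking
values in $\cW_\xi$. The edges of $J$ preserve each $\cW_\xi$, so
$\Psi_{j-1}(x)=\sum_\xi\Psi_{j-1}(x^\xi)$.

For good $\xi$, let $S(\xi)$ be the set of endpoints of all edges of color
$j$. For bad $\xi$, include only the edges with $y(e)\in F(\xi)$. The edges
of color $j$ form a matching, so Lemma~\ref{lem:edge} and
Claim~\ref{clm:escape} give
\[
\Psi_j(x)\le\sum_\xi\Bigl(\Psi_{j-1}(x^\xi)
+\kappa\bigl\|x^\xi_{S(\xi)}\bigr\|^2\Bigr).
\]
It therefore suffices to fix $\xi$, put $S=S(\xi)$, and prove
\begin{equation}\label{eq:goal}
\Psi_{j-1}(x)+\kappa\|x_S\|^2\le\kappa_j\|x\|^2
\end{equation}
for $\cW_\xi$-valued $x$. Note that $\Psi_{j-1}\le\Phi_J$. Note also that
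distinct vertices of $S$ are at distance at least $2R$ in $J$. For
endpoints of different edges this follows from the coloring. For the two
endpoints of one edge it follows from the girth, since that edge is not in
$J$.

\smallskip\noindent\emph{Case I: $\xi$ is good.}
Lemma~\ref{lem:ihara} gives $\Phi_J(x)\le\kappa\|x\|^2$ for all
$\cW_\xi$-valued $x$. Lemma~\ref{lem:sparse}, with $U$ the set of all
vertices, then gives \eqref{eq:goal} with the smaller constant $\kappa_0$.

\smallskip\noindent\emph{Case II: $\xi$ is bad.}
Each hash is assigned to at most $2dn/|Y|$ edges, so $|S|\le4d2^{-f}n$. Let
$U$ be the set of vertices at distance less than $L$ from $S$ in $J$. By
\eqref{eq:large}, $|U|\le d^L|S|\le\alpha n$. Lemmas~\ref{lem:small}
and~\ref{lem:ihara} show that every $\bar x$ supported on $U$ satisfies
\[
\Phi_J(\bar x)\le\Phi_{J[U]}(\bar x)\le\kappa\|\bar x\|^2 .
\]
Split $x$ into $x'$ and $x''$ by Lemma~\ref{lem:ims}, applied to $J$, $S$
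and $L$. The vector $x'$ is supported on $U$ and equals $x$ on $S$, so
Lemma~\ref{lem:sparse} gives
\[
\Psi_{j-1}(x')+\kappa\|x_S\|^2\le\kappa_0\|x'\|^2\le\kappa_{j-1}\|x'\|^2 .
\]
By induction, $\Psi_{j-1}(x'')\le\kappa_{j-1}\|x''\|^2$. The form
$\Psi_{j-1}$ differs from the adjacency form of $J$ by multiples of the
terms $\|x_u\|^2$, and these split exactly. Hence
\[
\Psi_{j-1}(x)\le\Psi_{j-1}(x')+\Psi_{j-1}(x'')+\frac{2d}{L^2}\|x\|^2,
\]
and \eqref{eq:goal} follows.
\end{proof}

Since $H$ is $d$-regular,
$\Psi_s(x)=\langle x,Ax\rangle-d(t+\delta)\|x\|^2$. By
Claim~\ref{clm:induct}, the largest eigenvalue of $A/d$ is at most
\[
\frac{1/t+qt}d+\delta+\frac2{R^2}+\frac{2s}{L^2}.
\]
The first term is at most
$(\mu+q/\mu+\gamma\mu)/d\le\max\{\lambda_2,\rho_d\}+\varepsilon/4$. The
second is at most $\lambda_1+\varepsilon/4$. Each of the last two is at
most $\varepsilon/4$.

Replacing $\Pi$ by $-\Pi$ changes neither the good frequencies nor the norm
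in Claim~\ref{clm:escape}, so the same bound holds for $-A/d$. Thus
$\|A\|/d\le\lambda_1+\max\{\lambda_2,\rho_d\}+\varepsilon$. The remaining
eigenvalues of $G\lay H$ are those of $H$. This proves
Theorem~\ref{thm:product}.\qed

\section{The base graph}\label{sec:base}

It remains to prove Proposition~\ref{prop:base}. We need one graph of
constant size to start from. Building on \cite{Fri08}, Paredes \cite{Par20}
proved that for every $\varepsilon>0$, every $c<1/4$ and all large $n$,
there is a $d$-regular graph on $(1+o(1))n$ vertices with
$\lambda\le\rho_d+\varepsilon$ and girth at least $c\log_{d-1}n$. In
particular, for arbitrarily large $g$ there is
\begin{equation}\label{eq:inv}
\text{an $(n,d,\rho_d+\varepsilon)$-graph of girth at least $g$ with
$n\le d^{6g}$.}
\end{equation}
The deterministic algorithm of \cite{Par20} gives girth only of order
$\sqrt{\log n}$, which is too small for our purpose. We keep the girth
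logarithmic by taking cyclic lifts.

\begin{lemma}\label{lem:triple}
Let $g$ be sufficiently large in terms of $d$ and $\varepsilon$. Given a
graph $H$ as in \eqref{eq:inv}, one can compute in time
$2^{O_{d,\varepsilon}(g)}$ a lift that satisfies \eqref{eq:inv} with $3g$
in place of $g$.
\end{lemma}

\begin{proof}
Choose a prime $p$ with $4nd^{3g}\le p\le8nd^{3g}$. Then
$np\le8d^{15g}\le d^{18g}$. Give the edges independent uniform values
$\omega_{uu'}=-\omega_{u'u}\in\Z_p$, and form the lift with fiber $\Z_p$ in
which $\tau_{uu'}$ adds $\omega_{uu'}$.

A cycle of the lift projects to a closed walk that is nonbacktracking, also
at its starting point, and whose values sum to zero. Let $Z_1$ count such
walks of length less than $3g$. We claim that a closed, cyclically
nonbacktracking walk of length less than $3g$ crosses some edge more often
in one direction than in the other. Suppose it does not. Then it uses each
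of its edges at least twice, and these edges do not form a single cycle.
They form a connected graph of minimum degree at least $2$, so they contain
two distinct cycles $\Gamma,\Gamma'$. The symmetric difference of these
also contains a cycle. Counting edges,
\[
2|\Gamma\cup\Gamma'|=|\Gamma|+|\Gamma'|+|\Gamma\triangle\Gamma'|\ge3g,
\]
so the walk has length at least $3g$, a contradiction. Since $p>3g$, the
sum of values along each of these short walks is therefore uniform. Hence
$\E Z_1\le nd^{3g}/p\le1/4$.

The new eigenvalues of the lift are those of the one-dimensional
connections $\chi(\omega_{uu'})$, for the nontrivial characters $\chi$ of
$\Z_p$. Let $B_\chi$ be their nonbacktracking operators, and put
\[
k=\Bigl\lceil\frac{\log(4np)}{\log(1+\varepsilon)}\Bigr\rceil,\qquad
Z_2=\bigl((1+\varepsilon)^2q\bigr)^{-k}\sum_{\chi\ne1}\|B_\chi^k\|_F^2 .
\]
A $k$-pair that is not doubled contributes zero in expectation. Since
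$k=\Theta_{d,\varepsilon}(g)$, Lemma~\ref{lem:count} applies with
$\gamma=\varepsilon$ when $g$ is large. It gives
$\E Z_2\le np(1+\varepsilon)^{-k}\le1/4$.

Suppose $Z_1+Z_2<1$. Then the lift has girth at least $3g$, and
$r(B_\chi)<(1+\varepsilon)\sqrt q$ for all $\chi\ne1$. By
Lemma~\ref{lem:ihara}, its new adjacency eigenvalues have absolute value at
most $(2+\varepsilon)\sqrt q\le d(\rho_d+\varepsilon)$.

We find such values by the method of conditional expectations. Use
\eqref{eq:frob} and the identity
$\sum_{\chi\ne1}\chi(\omega)=p\cdot\mathbf 1[\omega=0]-1$. They express
$Z_1+Z_2$ as a constant plus a rational combination of
$2^{O_{d,\varepsilon}(g)}$ indicators, each saying that the values along a
given closed walk sum to zero. When some values are fixed, each such event
has conditional probability $0$, $1$ or $1/p$, and it is easy to tell
which. So we can fix the values one at a time, in the stated total time,
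without increasing the conditional expectation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
By exhaustive search, find one graph satisfying \eqref{eq:inv} with a girth
parameter large enough for Lemma~\ref{lem:triple}. The time this takes
depends only on $d$ and $\varepsilon$. Apply the lemma until the girth
parameter is at least $g$. It triples at each step, so the total time is
$2^{O_{d,\varepsilon}(g)}$.
\end{proof}

\begin{thebibliography}{JMOPT22}

\bibitem[ACKM19]{ACKM19} N. Agarwal, K. Chandrasekaran, A. Kolla and
V. Madan, On the expansion of group-based lifts, \emph{SIAM J. Discrete
Math.} 33 (2019).

\bibitem[Alo21]{Alo21} N. Alon, Explicit expanders of every degree and
size, \emph{Combinatorica} 41 (2021); arXiv:2003.11673.

\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad and
R. Peralta, Simple constructions of almost $k$-wise independent random
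variables, \emph{Random Structures Algorithms} 3 (1992).

\bibitem[AHL02]{AHL02} N. Alon, S. Hoory and N. Linial, The Moore bound for
irregular graphs, \emph{Graphs Combin.} 18 (2002).

\bibitem[Bas92]{Bas92} H. Bass, The Ihara--Selberg zeta function of a tree
lattice, \emph{Internat. J. Math.} 3 (1992).

\bibitem[BT11]{BT11} A. Ben-Aroya and A. Ta-Shma, A combinatorial
construction of almost-Ramanujan graphs using the zig-zag product,
\emph{SIAM J. Comput.} 40 (2011).

\bibitem[BL06]{BL06} Y. Bilu and N. Linial, Lifts, discrepancy and nearly
optimal spectral gap, \emph{Combinatorica} 26 (2006).

\bibitem[CCM24]{CCM24} G. Cohen, I. Cohen and G. Maor, Tight bounds for the
zig-zag product, ECCC TR24-089 (2024).

\bibitem[CFKS87]{CFKS87} H. Cycon, R. Froese, W. Kirsch and B. Simon,
\emph{Schr\"odinger Operators}, Springer, 1987.

\bibitem[Fri08]{Fri08} J. Friedman, A proof of Alon's second eigenvalue
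conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008),
no.~910.

\bibitem[JMOPT22]{JMOPT22} F. G. Jeronimo, T. Mittal, R. O'Donnell,
P. Paredes and M. Tulsiani, Explicit abelian lifts and quantum LDPC codes,
\emph{Proc. ITCS} (2022); arXiv:2112.01647.

\bibitem[JMRW22]{JMRW22} F. G. Jeronimo, T. Mittal, S. Roy and
A. Wigderson, Almost Ramanujan expanders from arbitrary expanders via
operator amplification, \emph{Proc. FOCS} (2022).

\bibitem[KPV26]{KPV26} O. Kharlampovich, I. Pak and A. Vdovina, Strongly
explicit Ramanujan 2-lift towers via Hilbert modular forms,
arXiv:2610.39485 (2026).

\bibitem[LPS88]{LPS88} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan
graphs, \emph{Combinatorica} 8 (1988).

\bibitem[Mar88]{Mar88} G. A. Margulis, Explicit group-theoretical
constructions of combinatorial schemes and their application to the design
of expanders and concentrators, \emph{Problems Inform. Transmission} 24
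(1988).

\bibitem[MOP20]{MOP20} S. Mohanty, R. O'Donnell and P. Paredes, Explicit
near-Ramanujan graphs of every degree, \emph{Proc. STOC} (2020);
arXiv:1909.06988.

\bibitem[Mor94]{Mor94} M. Morgenstern, Existence and explicit constructions
of $q+1$ regular Ramanujan graphs for every prime power $q$,
\emph{J. Combin. Theory Ser. B} 62 (1994).

\bibitem[Nil91]{Nil91} A. Nilli, On the second eigenvalue of a graph,
\emph{Discrete Math.} 91 (1991).

\bibitem[OAI26]{OAI26} OpenAI, Deterministic nonbipartite Ramanujan graphs
in every fixed degree, preprint, github.com/openai/math (September 2026).

\bibitem[Par20]{Par20} P. Paredes, Spectrum preserving short cycle removal
on regular graphs, \emph{Proc. STACS} (2021); arXiv:2002.07211.

\bibitem[RVW02]{RVW02} O. Reingold, S. Vadhan and A. Wigderson, Entropy
waves, the zig-zag graph product, and new constant-degree expanders,
\emph{Ann. of Math.} 155 (2002), 157--187.

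\bibitem[Sho90]{Sho90} V. Shoup, New algorithms for finding irreducible
polynomials over finite fields, \emph{Math. Comp.} 54 (1990).

\end{thebibliography}

\end{document}
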